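# Arnold diffusion in the stripes of weakly coupled Hamiltonian maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** At weak coupling $K$, the globally coupled map of Konishi and Kaneko has stripes of initial conditions in which Arnold diffusion is expected on numerical grounds. We prove that it occurs. For four particles, or any larger even number, and for an open and dense set of small $K$, there are orbits that remain in a stripe of width $O(\sqrt K)$ while a relative momentum changes by an amount independent of $K$. The map is not modified and no second small parameter is introduced. The proof does not estimate the exponentially small splitting of separatrices. It shows that a barrier to diffusion would produce a family of complex orbits which cannot exist.

*A positive Lyapunov exponent shows that motion across a resonance is unstable. It does not show that an orbit travels along the resonance, and at weak coupling this transport is too slow to follow numerically. Here it is established for a standard model of coupled particles. The particles form two nearly antipodal pairs, and the relative velocity of the pairs drifts while the members of each pair repeatedly overtake one another.*

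## I. Introduction

In a weakly chaotic Hamiltonian system most initial conditions (ICs) generate regular motion. Custódio, Manchein and Beims [1] found that the remaining ICs form stripes which widen with the nonlinear parameter. For four globally coupled particles [2,3] they identified these stripes as the ICs in which Arnold diffusion occurs. Their evidence consists of finite-time Lyapunov exponents. The purpose of this work is to prove that diffusion does occur in this model at arbitrarily weak coupling.

The rigorous results known to us do not apply to it. Arnold's example [4] and its variational treatment [5] have two parameters, and the second is taken small after the first has been fixed. With a single parameter, diffusion is known for generic smooth perturbations [6,7]. For analytic systems it is known generically in the a priori chaotic [8] and a priori unstable [9,10] cases, and a recent preprint treats generic analytic nearly integrable Hamiltonians [11]. These theorems vary the perturbation in a function space, so they give no information on a prescribed family. Here only $K$ varies. To our knowledge, diffusion in the Konishi–Kaneko map at arbitrarily small $K$ has not been proved before.

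Several ideas are borrowed. The cylinder on which the perturbation vanishes is Arnold's [4], and the use of minimizing homoclinic orbits follows Bessi [5]. Transporting open sets along homoclinic excursions is in the spirit of [8,12]. Gluing complex invariant curves is Ushiki's argument [13], and we use two theorems of Avila [14]. The new steps are the reduction of the model, the rigidity of a barrier, and its exclusion by value-distribution estimates.

Section II presents the model, the theorem and the geometry of the stripe. Section III describes a hypothetical barrier. Sections IV and V exclude its two possible forms, and Sec. VI contains final remarks.

## II. Stripes in coupled maps

The model is
$$
p^{(i)}_{t+1}=p^{(i)}_t+\frac{K}{2\pi\sqrt{N-1}}\sum_{j=1}^N\sin[2\pi(x^{(j)}_t-x^{(i)}_t)],\qquad x^{(i)}_{t+1}=x^{(i)}_t+p^{(i)}_{t+1}. \tag{1}
$$
The case studied in [1] is $N=4$. We follow the momenta in $\mathbb R$.

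**Theorem.** *There is an absolute constant $b_0>0$ with the following property. Let $N\ge4$ be even and $0<a<b\le b_0$. There are $K_0>0$ and an open dense subset of $(0,K_0)$ such that, for each $K$ in this subset, a nonempty open set of ICs satisfies*
$$
a/2<2\pi\big(p^{(1)}_0-p^{(3)}_0\big)<a,\qquad 2\pi\big(p^{(1)}_n-p^{(3)}_n\big)>b
$$
*for some $n$, and*
$$
|p^{(1)}_t-p^{(2)}_t|<2\sqrt K,\qquad |p^{(3)}_t-p^{(4)}_t|<2\sqrt K\qquad(0\le t\le n).
$$

Put $x^{(3)}=-x^{(2)}$ and $x^{(4)}=-x^{(1)}$. Place half of any remaining particles at rest at $0$ and half at $1/2$. These conditions are invariant, and for $N=4$ they give zero total momentum and center of mass, as in [1]. Set
$$
q=2\pi(x^{(1)}-x^{(2)})-\pi,\qquad \psi=2\pi(x^{(1)}+x^{(2)})-\pi,\qquad \varepsilon=2K/\sqrt{N-1}.
$$
With $\xi=(q,\psi)$ and $\Delta\xi_t=\xi_{t+1}-2\xi_t+\xi_{t-1}$, Eq. (1) becomes
$$
\Delta\xi_t=\varepsilon\nabla V(\xi_t),\qquad V=(1-\cos q)(1-\cos\psi). \tag{2}
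$$
Write $(u_t,I_t)=\xi_t-\xi_{t-1}$. Equation (2) defines an entire invertible map $F$ preserving $\Omega=du\wedge dq+dI\wedge d\psi$.

The *stripe* is the set $|u|<6\sqrt\varepsilon$. A *drift* is an orbit segment in the stripe that starts with $a/2<I<a$ and ends with $I>b$. Having a drift is an open condition on $\varepsilon$, and a drift gives the open set of ICs in the theorem. So it suffices to find drifts for a dense set of small $\varepsilon$.

### A. The invariant cylinder

The cylinder $q=u=0$ is filled by invariant circles $T_\omega=\{I=\omega\}$, on which $\psi_t=\theta+\omega t$. Its normal variational equation is
$$
\Delta y_t=\varepsilon[1-\cos(\theta+\omega t)]\,y_t. \tag{3}
$$
In the variables $(y_t,y_t-y_{t-1})$ the transfer matrices are nonnegative. For $0<\omega<2\pi$ the product of two consecutive ones is positive. Hence (3) is uniformly hyperbolic for every $\varepsilon>0$.

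Let $e^u,e^s$ span the unstable and stable directions, with $e^u$ having $q$-component $1$ and $\Omega(e^u,e^s)=1$. Their multipliers are $\mu(\theta,\omega)>1$ and $1/\mu$. Put $\nu=\partial_\theta\log\mu$.

The derivative along the cylinder grows only linearly, so its invariant manifolds and their fibers are smooth [15]. With $b_t=(\theta+t\omega,\omega)$ on the cylinder, the unstable manifold is parametrized by Poincaré's limit
$$
P(\theta,\omega,z)=\lim_{n\to\infty}F^n\Big(b_{-n}+\frac{z\,e^u(b_{-n})}{\mu(b_{-1})\cdots\mu(b_{-n})}\Big). \tag{4}
$$
The stable manifold has an analogous parametrization $Q(\theta,\omega,w)$. They satisfy
$$
F\circ P=P(\theta+\omega,\omega,\mu z),\qquad F\circ Q=Q(\theta+\omega,\omega,w/\mu).
$$
For fixed $\omega$ they are injective immersions, analytic in $(\theta,\varepsilon)$ and entire in $z$ or $w$.

The map $P+Q-b_0$ defines a *chart* $(\theta,\omega,z,w)$ near the cylinder, which we take inside the stripe. In it,
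$$
F=(\theta+\omega,\ \omega,\ \mu z,\ w/\mu)+zw\cdot(\text{smooth}).
$$
Consider a passage $X_0,\dots,X_n$ through the chart, and let $E=z_tw_t$ at $t=\lfloor n/2\rfloor$. Then all $z_tw_t$ are comparable to $E$, and
$$
|z_t|\le e^{-c(n-t)},\quad |w_t|\le e^{-ct},\quad (\theta_t,\omega_t)=(\theta_0+t\omega_0,\omega_0)+O(n^2|E|). \tag{5}
$$
By invariance of the unstable cone, $z_n$ is a monotone function of $z_0$ when the other initial coordinates are fixed. Constants in the chart may depend on $\varepsilon$.

For a real slope $\kappa$, put $v^s=\partial_\theta+\kappa w\partial_w$ and $v^u=\partial_\theta+\kappa z\partial_z$. Define
$$
J^s_\kappa=\omega+z\,\Omega(\partial_z,v^s)|_{z=0},\qquad J^u_\kappa=\omega+w\,\Omega(\partial_w,v^u)|_{w=0}.
$$

**Lemma 1.** *For fixed $\kappa,\kappa'$ and $n\to\infty$,*
$$
J^u_{\kappa'}(X_n)-J^s_\kappa(X_0)=-E\Big[\kappa+\kappa'-\sum_{t<n}\nu(\theta_0+t\omega_0,\omega_0)+o(1)\Big]. \tag{6}
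$$

*Proof.* Forward iteration shows that $\Omega(\partial_\omega,\partial_\theta)=1$ and $\Omega(\partial_\omega,\partial_w)=\Omega(\partial_\theta,\partial_w)=0$ on $z=0$. Thus $dJ^s_\kappa=\Omega(\cdot,v^s)$ there. Likewise $dJ^u_\kappa=\Omega(\cdot,v^u)$ on $w=0$.

The derivative of $F$ changes the slope of $v^s$ from $\kappa$ to $\kappa-\nu$. Since $F$ is symplectic, $J^s_{\kappa-\nu}\circ F-J^s_\kappa$ vanishes to second order on $z=0$. It also vanishes on $w=0$, so it is $O((1+|\kappa|)z^2|w|)$. Similarly, $J^u_{\kappa+\nu}\circ F-J^u_\kappa=O((1+|\kappa|)|z|w^2)$.

Transport $\kappa$ forward and $\kappa'$ backward to the middle of the passage. By (5) the accumulated error is $o(|E|)$. At the middle,
$$
J^s=\omega+E[\gamma+\kappa_t+o(1)],\qquad J^u=\omega+E[\gamma-\kappa'_t+o(1)],
$$
where $\gamma=\Omega(e^u,\partial_\theta e^s)=\Omega(e^s,\partial_\theta e^u)$. Subtracting gives (6). ∎

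### B. Kinks

Fix $\omega$, and omit it from $P$ and $Q$. A *kink* is a minimizer of
$$
\mathcal A=\sum_t\big[\tfrac12u_t^2+\tfrac12(I_t-\omega)^2+\varepsilon V(\xi_t)\big]
$$
among sequences with $q_{-\infty}=0$ and $q_{+\infty}=2\pi$. From now on the lift of $Q$ is based at $q=2\pi$.

**Lemma 2.** *Kinks exist. They are orbits homoclinic to $T_\omega$, lie in the stripe, and have $q_t$ strictly increasing. Let $\omega\in[a,1]$ and $\varepsilon<\varepsilon_0(a)$. If $P(\theta,z)=Q(\sigma,w)$ is the time-zero point of a kink, then*
$$
|I_t-\omega|\le C_a\varepsilon,\qquad |\psi_t-\theta-\omega t|\le\varepsilon^{1/3},\qquad|\sigma-\theta|\le\varepsilon^{1/3}. \tag{7}
$$

*Proof.* Clipping $q$ to $[0,2\pi]$ lowers the action. Shift time so that $0$ is the last time with $q\le\pi$. Replacing $q_t$ by $\min(q_t,2\pi-q_t)$ for $t\le0$ does not raise the action. Lower semicontinuity gives a minimizer among sequences of this form. It has the required limits because finite action forces $u\to0$, $I\to\omega$ and $1-\cos q\to0$.

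Every minimizer has this form after a shift, since it and its folded version solve (2) and agree for $t\ge0$. Thus $q_t$ is convex up to its passage through $\pi$ and concave afterwards, so it increases strictly. Summing $u_{t+1}^2-u_t^2\le2\varepsilon(u_t+u_{t+1})$ gives $u_t^2\le8\pi\varepsilon$.

Let $g_t=1-\cos q_t$ and $t\le0$. Compare the past of the kink with $q_s=q_t(1-\sqrt\varepsilon)^{t-s}$, $I_s=\omega$. This bounds the action of the past by $C\sqrt\varepsilon\,q_t^2$. In particular $I_s$ is close to $\omega$, so one of any two consecutive values of $1-\cos\psi_s$ is bounded below. Hence
$$
\sum_{s\le t}g_s\le C_a\varepsilon^{-1/2}g_t .
$$
The same holds for the future when $t\ge1$. By (2), the quantity
$$
\tilde I_t=I_t+\varepsilon g_t\frac{\cos(\psi_t-I_t/2)}{2\sin(I_t/2)}
$$
has increments bounded by $C_a(\varepsilon|g_{t+1}-g_t|+\varepsilon^2g_t)$. Summing over the appropriate half-line gives $|I_t-\omega|\le C_a\varepsilon g_t$. Therefore $\sum|I_t-\omega|\le C_a\sqrt\varepsilon$, and (7) follows. ∎

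For $\varepsilon\le1/2$, Eq. (2) gives $q_{t+1}\le3q_t$ along a kink, and the symmetric bound for $2\pi-q$. Consequently,
$$
\sin(q_t/2)\ge c\,3^{-|t|}\sin(q_0/2), \tag{8}
$$
with an absolute $c>0$.

Let $Z$ be the closed set of $(\theta,z)$, $z>0$, for which $P(\theta,z)$ lies on a kink. It is invariant under $\theta\mapsto\theta+2\pi$ and under the time shift, and its quotient by them is compact.

At a kink, $W^u(T_\omega)$ and $W^s(T_\omega)$ are locally graphs over $\xi_0$. Otherwise a Jacobi field vanishing at $t=0$, extended by zero to one side, would be a null vector of the nonnegative second variation without solving the Jacobi equation.

Let $L(\xi_0)$ be the action of the two half-orbits through $\xi_0$, minus the minimal action. Then $L\ge0$ is analytic, and $dL$ is the difference between the unstable and stable momenta. A kink that comes close to the cylinder near $q=2\pi$ stays there, by monotonicity, so it lies on the local stable manifold. Hence $Z=\{L=0\}$ locally. Both $(\theta,z)$ and $(\sigma,w)$ serve as local coordinates for $\xi_0$.

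It follows that either $Z$ is the whole half-plane, in which case we call $(\varepsilon,\omega)$ *unsplit*, or its quotient is a finite graph with analytic edges.

We also need a gluing construction. Given two injective holomorphic immersions of plane domains into $\mathbb C^4$, identify the points at which their image germs coincide. By the identity theorem the result is a Hausdorff Riemann surface. It contains both domains and has no compact component.

**Lemma 3** (Ushiki's argument). *Fibers $P(\theta,\cdot)$ and $Q(\sigma,\cdot)$ have no common arc.*

*Proof.* Otherwise the glued surface is connected and contains $\mathbb C$ properly, since $Q(\sigma,0)$ is not on the unstable fiber. Such a surface is the sphere, which is compact. ∎

## III. Barriers in the stripe

Assume that there is no drift. Let $U$ be the open set of endpoints of orbit segments in the stripe that start with $a/2<I<a$. Let $O$ be the set of frequencies whose local stable manifold meets $U$. It is open, and
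$$
\omega_*=\sup O\in[a,b].
$$

Consider a compact arc in $W^u(T_\omega)$, $\omega\in\overline O$, whose past lies in the stripe. Call it *rising* if it lies in the chart, the coordinate $z$ has opposite signs at its ends, and the frequency coordinate exceeds $\omega_*$ wherever $z=0$.

**Lemma 4.** *There is no rising arc.*

*Proof.* Let $(\theta_0,\omega,0,w_0)\in U$, and let $(\theta(s),z(s))$ be an arc in the local unstable manifold of $T_\omega$. Start at $(\theta_0,\omega+\beta(s)/n,z_0,w_0)$. Here $\beta(s)$ is $\theta(s)-\theta_0-n\omega$ reduced by a multiple of $2\pi$ independent of $s$, and $z_0$ is chosen so that $z_n=z(s)$. For large $n$ these points lie in $U$. By (5) their $n$th iterates converge uniformly to the given arc.

By iteration and continuity in $\omega$, a rising arc is thus a uniform limit of arcs in $U$. These meet $z=0$ at a frequency above $\omega_*$, which is impossible. ∎

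In the rest of this section kinks have frequency $\omega_*$. For a point near a kink, let $z^+,\omega^+$ be its chart coordinates after a fixed large number of iterates. A point of $W^u(T_{\omega_*})$ differs from the point of $W^s(T_{\omega_*})$ over the same $\xi_0$ by the momentum $dL$. The identities for $\Omega$ in Lemma 1 therefore give, in the coordinates $(\sigma,w)$,
$$
z^+=\rho L_w+O(|dL|^2),\qquad \omega^+-\omega_*=L_\sigma+O(|L_w|+|dL|^2), \tag{9}
$$
with $\rho\ne0$. Since $L\ge0$, we also have $|dL|^2\le CL$.

**Lemma 5.** *If $(\varepsilon,\omega_*)$ is not unsplit, neither $\theta$ nor $\sigma$ is constant on an edge of $Z$, and each takes all values modulo $2\pi$ on $Z$.*

*Proof.* Fix $(\bar\sigma,\bar w)\in Z$. We claim that near this point every zero of $z^+$ with $\sigma>\bar\sigma$ and $L>0$ has $\omega^+>\omega_*$. By (9), it suffices to show that the semianalytic set
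$$
\{\sigma>\bar\sigma,\ L>0,\ |L_w|\le CL_\sigma^2,\ L_\sigma\le0\}
$$
does not accumulate at the point. If it did, curve selection [16] would give an analytic curve entering the set from that point. Along it $\dot\sigma>0$, so $\dot L\le C'L_\sigma^2\le C''L$. As $L$ starts at zero, it would vanish identically. This proves the claim.

Call an edge leaving the point *upward* if $\sigma$ increases along it. There cannot be two upward edges. If there were, a generic line $\sigma=\sigma_1$ slightly above $\bar\sigma$ would contain a segment between consecutive zeros of $L$. Near its ends $L_w$ has opposite signs and is comparable to $|dL|$. A slightly shorter segment would give a rising arc.

Suppose $\theta$ is constant on an edge. By analyticity the whole unstable fiber, $z>0$, lies in $Z$. Its image in the finite graph is a closed curve, so $\sigma$ is periodic along it. By Lemma 3, $\sigma$ is not constant. At a minimum of $\sigma$ there are two upward edges, a contradiction. The reversal $(q_t,\psi_t)\mapsto(2\pi-q_{-t},-\psi_{-t})$ preserves kinks and exchanges $\theta$ with $-\sigma$. So $\sigma$ is not constant on an edge either.

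Finally, every point has an upward edge. At $(\bar\sigma,\bar w\pm r)$, for small $r$, the derivative $L_w$ has opposite signs and $|dL|^2\le CL\le C'r|L_w|$. Thus $z^+$ has opposite signs there. Without an upward edge, the parallel segment at a slightly larger $\sigma$ would avoid $Z$ and give a rising arc.

Following upward edges in the finite graph makes $\sigma\to\infty$. By (7), also $\theta\to\infty$. ∎

**Proposition 1.** *If there is no drift, then $\omega_*/2\pi$ is irrational. If moreover $(\varepsilon,\omega_*)$ is not unsplit, there are real-analytic functions $G,S$ on $\mathbb R$ and a constant $c_0>0$ such that $G'$ is $2\pi$-periodic,*
$$
G'(\theta+\omega_*)-G'(\theta)=\nu(\theta), \tag{10}
$$
*and, for every real $\tau$, the point*
$$
P\big(\tau,e^{G(\tau)}\big)=Q\big(S(\tau),-c_0e^{-G(S(\tau))}\big) \tag{11}
$$
*lies on a kink.*

*Proof.* **Two successive kinks.** Suppose first that the pair is not unsplit. Call a point of $Z$ regular if, nearby, $Z$ is a smooth curve $\delta=0$, $L$ is $\delta^{2j}$ times a positive function, and $d\theta,d\sigma\ne0$ along $Z$. All but countably many points have regular orbits. At these points define the slopes along $Z$,
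$$
\kappa^u=\frac{d\log z}{d\theta},\qquad \kappa^s=\frac{d\log|w|}{d\sigma}.
$$
Take two such points $X,X'$ and a sequence $n\to\infty$ with $\sigma(X)+n\omega_*\to\theta(X')$ modulo $2\pi$. We show that
$$
D_n:=\kappa^s(X)+\kappa^u(X')-\sum_{t<n}\nu(\sigma(X)+t\omega_*)\longrightarrow0. \tag{12}
$$
Shifting the points along their orbits only relabels $n$. So we may put $X$ on the stable side of the chart and $X'$ on the unstable side.

Take an arc in $W^u(T_{\omega_*})$ crossing $Z$ transversally at $X$. On it the chart coordinate $z_0$ is comparable to $\delta^{2j-1}$ and takes both signs. As $\delta\to0$, the conormal $dL/|dL|$ becomes orthogonal to the tangent $v^s$ of $Z$. Hence $J^s_{\kappa^s}-\omega_*=o(|z_0|)$ on the arc.

For large $n$, a subarc with exponentially small $\delta$ is carried by $F^n$ close to a prescribed short segment of the unstable fiber through $X'$. Using the other sign of $\delta$ gives the mirror image of this segment under $q\mapsto-q$. Thus the sign of $E$ is at our disposal.

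By (9), $z^+$ changes sign along the segment and vanishes only at $X'$. So $z^+$ also changes sign on the image subarc, and its zeros $X_n$ tend to $X'$ or its mirror image.

At such a zero put $\eta=\omega^+-\omega_*$. Then $X_n=Y+\eta\,\partial_\omega Q+O(\eta^2)$, with $Y\in W^s(T_{\omega_*})$. The conormal argument, with the two manifolds exchanged, gives
$$
J^u_{\kappa^u}(Y)-\omega_*=o(|w(Y)|)=o(|E|+|\eta|),
$$
where $w(Y)$ is the chart coordinate. At $X'$ we have $dJ^u_{\kappa^u}(\partial_\omega Q)=\Omega(\partial_\omega Q,v^u)=d\sigma/d\theta\ne0$. Lemma 1 now yields
$$
\big(d\sigma/d\theta+o(1)\big)\,\eta=-E\,\big(D_n+o(1)\big).
$$
If (12) failed, one choice of the sign of $E$ would give a rising arc.

**Rational frequency.** Suppose $k\omega_*\in2\pi\mathbb Z$, and put $\lambda(\theta)=\sum_{t<k}\log\mu(\theta+t\omega_*)$. The trace $2\cosh\lambda$ of the $k$-step transfer matrix of (3) is a trigonometric polynomial of degree exactly $k$. So $\lambda$ is not constant.

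In the case just considered, Lemma 5 lets us choose $\theta(X')=\sigma(X)$ modulo $2\pi$, with $\lambda'(\sigma(X))\ne0$. Then $D_n$ grows linearly along multiples of $k$, contradicting (12).

In the unsplit case, $(\theta,z)$ and $(\sigma,w)$ are two coordinate systems on the same surface. Put
$$
(d_1,d_2)=(dz^+,d\omega^+)(\partial_\omega P).
$$
This pair never vanishes, because $\partial_\omega P$ is not tangent to the surface. Moreover,
$$
d_1=\rho\,\Omega(\partial_\omega P,\partial_w)=\rho\,\partial\theta/\partial w, \tag{13}
$$
which is also a nonzero multiple of $\partial\sigma/\partial z$. Along stable fibers $\theta$ is periodic, and along unstable fibers $\sigma$ is periodic. Neither is constant, by Lemma 3. So $d_1$ changes sign along every fiber of either kind.

Choose $\sigma_0$ with $\lambda'(\sigma_0)\neq0$. On the unstable fiber $\theta=\sigma_0$, choose a short segment across which $d_1$ changes sign and on which $d_2\neq0$. On the stable fiber $\sigma=\sigma_0$, choose an arc on which $d_1$ has a prescribed sign, does not vanish, and varies by a sufficiently large factor.

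Move this arc to frequency $\omega_*-\eta\in O$, keeping $(\theta,z)$ fixed, and let $\eta\downarrow0$. It enters the chart with $z_0=-\eta(d_1+o(1))$ and $\omega_0-\omega_*=O(\eta)$. For a suitable multiple $n$ of $k$, of order $\log(1/\eta)$, a subarc leaves the chart close to the chosen segment or its mirror image. Here $|E|\asymp\eta$, and Lemma 1 gives
$$
\eta_1:=\omega_n-\omega_*=E\,(n/k)\,\lambda'(\sigma_0)+O(\eta).
$$
Thus $|\eta_1|\gg\eta$, and its sign is at our disposal. After the second kink,
$$
z^+=\pm\eta_1(d_1+o(1)),\qquad \omega^+-\omega_*=\eta_1(d_2+o(1)).
$$
Choosing $\eta_1d_2>0$ gives a rising arc. So $\omega_*/2\pi$ is irrational in both cases.

**Irrational frequency.** Suppose again that the pair is not unsplit. Fixing $X$ in (12) shows that $\kappa^u(X')$ is a function $\kappa(\theta(X'))$ of the phase alone. It is defined off a countable subset of the circle and is analytic on an interval. Invariance of $Z$ gives $\kappa(\theta+\omega_*)-\kappa(\theta)=\nu(\theta)$, which extends it analytically to the circle.

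The sum in (12) now telescopes, and $\kappa^s=-\kappa(\sigma)$. Integrating the two slopes gives (11) on an arc, with $G'=\kappa$. Since $Z$ is closed and analytic, (11) holds for all real $\tau$. ∎

Thus a barrier requires either an unsplit separatrix or the rigid family (11).

## IV. Stripes with complex phase

We now exclude (11) for a pair that is not unsplit. Write $\omega=\omega_*$, $H=\log(1/\varepsilon)$ and $\Sigma_y=\{|\operatorname{Im}\tau|<y\}$. We use standard facts on Hardy spaces and univalent functions [17,18].

**Lemma 6.** *After rescaling $e^u$ by a positive analytic periodic function, $P$ and $Q$ extend to injective holomorphic immersions of $\Sigma_H\times\mathbb C$. The multiplier $\mu$ extends holomorphically without zeros.*

*Proof.* Let $\mathcal L(y)$ be the Lyapunov exponent of (3) on $\operatorname{Im}\theta=y$. For an analytic $\mathrm{SL}(2,\mathbb C)$ cocycle over an irrational rotation of $\mathbb R/2\pi\mathbb Z$, the function $\mathcal L$ is convex and piecewise affine with integer slopes. The cocycle is uniformly hyperbolic wherever $\mathcal L$ is positive and locally affine [14, Theorems 5 and 6].

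Here $\mathcal L$ is a positive constant near $0$ and equals $\log(\varepsilon/2)+|y|$ for large $|y|$. It is therefore constant on $[-H,H]$, and the hyperbolic splitting extends holomorphically to $\Sigma_H$. Remove the poles of $e^u$ by a periodic holomorphic factor that is positive on $\mathbb R$, and keep $\Omega(e^u,e^s)=1$.

The limit (4) converges locally uniformly for small $z$, as in the real case. The functional equation extends it to all $z$. Near $z=0$ it is an embedding, and $F$ is invertible, so it is an injective immersion. The same applies to $Q$. ∎

This rescaling preserves the form of (10) and (11). Denote the two sides of (11) by $A(\tau)$ and $B(S(\tau))$.

For a complex orbit put
$$
m_t=|\operatorname{Im}q_t|+|\operatorname{Im}\psi_t|,\quad s_t=\sin\frac{q_t}2\sin\frac{\psi_t}2,\quad \ell_t=\log(1+|\Delta q_t|+|\Delta\psi_t|).
$$
The addition formula gives
$$
|V_q|+|V_\psi|\ge4|s|\max_\pm|\sin((\psi\pm q)/2)|\ge4|s|\sinh(m/2).
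$$
Together with $|s|\le e^{m/2}$ and (2), this implies
$$
m_t/2+\log|s_t|\le H+\ell_t. \tag{14}
$$
Let $\langle\cdot\rangle$ be a boundary mean with respect to harmonic measure. For a bounded holomorphic $f$ that is real at the base point, Kolmogorov's inequality reads
$$
\langle|f-f(\text{base})|^{1/2}\rangle\le C\langle|\operatorname{Im}f|\rangle^{1/2}.
$$
If the orbit at the base point is real, it follows that
$$
\langle\ell_t\rangle\le C+C\log\big(1+\langle|\operatorname{Im}\Delta\xi_t|\rangle\big). \tag{15}
$$

**Lemma 7.** *$G$ extends holomorphically to $\Sigma_H$.*

*Proof.* Constants in this proof may depend on $\varepsilon$ and $\omega$. Suppose that the largest strip of holomorphy is $\Sigma_h$, with $h<H$. The pairs $(\tau,\sigma)\in\Sigma_h^2$ at which the image germs of $A$ and $B$ coincide form a smooth complex curve, closed in $\Sigma_h^2$. Let $\mathcal C$ be its component containing the graph of $S$. Since $\operatorname{Im}\tau$ is bounded, its universal cover is the unit disc. Put the center over a real point, and let $\langle\cdot\rangle_r$ be the mean on the circle of radius $r$.

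By (7) and (8), for each $t$ there is a real $\tau\in[0,7]$ with $|s_t|\ge c\,3^{-|t|}$. Use (14), subharmonicity of $\log|s_t|$ at that point, and Harnack's inequality. For $r$ near $1$ they give
$$
\langle m_t\rangle_r\le C(1+|t|)+C\langle\ell_t\rangle_r .
$$
The number $N_r=\sup_t\langle m_t\rangle_r/(1+|t|)$ is finite, because the orbits converge uniformly at both ends on compact subsets of the disc. By (15), $N_r\le C+C\log(1+N_r)$. So $N_r$ is bounded, and so is $\langle\log^+|q_0|\rangle_r$.

Let $z=e^{G(\tau)}$. When $|z|\le1$ we have $|q_0|\le C|z|$. Hence in all cases
$$
\log|q_0|\le C+\log^+|q_0|-\log^-|z| .
$$
By subharmonicity, $\langle\log^-|z|\rangle_r$ is bounded. As $\log|z|$ is harmonic, $z$ belongs to the Nevanlinna class. Using $2\pi-q_0$ gives the same for the stable coordinate $w$. Thus $(\tau,z,\sigma,w)$ has a finite limit along almost every radius.

Fix such a radius. Its limit belongs to the analytic set $\{P(\tau,z)=Q(\sigma,w)\}$. A radius of the universal cover cannot converge inside $\mathcal C$, so one of the limiting phases, say $\tau$, lies on $\partial\Sigma_h$.

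The analytic set has dimension one at the limit. Otherwise the germs of the two surfaces would coincide there, and by continuation along $\mathcal C$ also at a kink. That is the unsplit case.

Therefore $e^G$ satisfies, near the boundary point, a monic polynomial equation with holomorphic coefficients. It follows that $G'$ continues across some boundary arc. Equation (10), irrationality and complex conjugation continue it across both boundary lines. This contradicts the choice of $h$. ∎

**Lemma 8.** *There is an absolute $C_0$ such that, with $Y=H-C_0$, Eq. (11) extends to $\Sigma_{Y+1}$. There $q_t$ and $\psi_t-\tau-\omega t$ are bounded uniformly in $t$.*

*Proof.* Glue the immersions $A$ and $B$ of $\Sigma_H$. The universal cover of the resulting noncompact surface is a plane domain. The two strips lift to it by univalent maps $\tilde A,\tilde B$ with $\tilde A=\tilde B\circ S$ on $\mathbb R$.

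Suppose that $S$ extends to $\overline{\Sigma_y}$ with $|S-\tau|\le1/10$. By (7) this holds for $y=0$. Let $R=H-y-1$ be large. Apply Koebe's distortion theorem to $\tilde A(\tau+1)-\tilde A(\tau)$ and to the equal increment of $\tilde B$. It gives $|\tilde A'(\tau)|\le2|\tilde B'(S(\tau))|$ on $\overline{\Sigma_y}$.

The growth and one-quarter theorems then show that $\tilde A$ maps the disc of radius $R/20$ about $\tau$ into the $\tilde B$-image of the disc of radius $R$ about $S(\tau)$. So $S=\tilde B^{-1}\tilde A$ extends to $\Sigma_{y+R/20}$, with $|S-\tau|\le2R$.

On $\mathbb R$ we have $|S-\tau|\le e^{-H/3}$. The three-lines theorem gives
$$
|S-\tau|\le2R\,e^{-(R/20-1)/3}\le1/10\quad\text{on }\overline{\Sigma_{y+1}},
$$
provided $R$ exceeds an absolute constant. Induction on $y$ proves the extension.

By (10), the fiber coordinates at time $t$ are
$$
z_t=e^{G(\tau+\omega t)+c_1t},\qquad w_t=-c_0e^{-G(S(\tau)+\omega t)-c_1t}
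$$
for a constant $c_1$. Their product is bounded, since $G'$ is periodic and $S-\tau$ is bounded. At each time one of them is therefore bounded. Representing the orbit by $P$ or $Q$ accordingly proves the last assertion. ∎

The strip in Lemma 8 is too wide when $\omega$ is small. The heuristic reason is that $\psi_t$ oscillates with amplitude about $\varepsilon e^{|\operatorname{Im}\tau|}/\omega^2$, while (14) keeps this amplitude bounded. The next proof makes this precise.

**Proposition 2.** *There is an absolute integer $T$ such that, if $a\le\omega\le1/T$ and $\varepsilon<\varepsilon_0(a)$, the family in Lemma 8 does not exist.*

*Proof.* All constants $C,c$ below are absolute. Shift time so that $|q_0(0)-\pi|\le1$. Write $\psi_t=\tau+\omega t+\varphi+f_t(\tau)$, with $\varphi$ a real constant and $|f_t|\le\varepsilon^{1/3}$ on $\mathbb R$.

Let $\langle\cdot\rangle_y$ be the mean on $\partial\Sigma_y$ for harmonic measure at $0$. We omit the index when $y=Y$. Put
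$$
M_t=\langle|\operatorname{Im}q_t|+|\operatorname{Im}f_t|\rangle .
$$
Green's function of $\Sigma_y$, between real points at distance $x$, is $\Gamma(x)=\log\coth(\pi|x|/4y)$.

**Lower bounds.** Subharmonicity and (8) give
$$
\langle\log|\sin(q_t/2)|\rangle_y\ge-C(1+|t|). \tag{16}
$$
For $k=1,2$ and $Y/2\le y\le Y$ we also have
$$
\langle\log|\sin(k\psi_t/2)|\rangle_y\ge ky/2-C-CM_t/Y. \tag{17}
$$
To see this, choose $|\tau_1|\le\pi$ where the comparison function $\sin(k(\tau+\omega t+\varphi)/2)$ has modulus one. For that function Jensen's formula at $\tau_1$ shows that the sum of $\Gamma$ over its zeros is at least $ky/2-1$. The function $\sin(k\psi_t/2)$ has a real zero within $\varepsilon^{1/3}$ of each of these zeros. The displacement changes the sum by $O(\varepsilon^{1/3}\log Y)$.

Thus $\log|\sin(k\psi_t/2)|-ky/2$ has mean at least $-C$ at $\tau_1$. It is bounded above by $|\operatorname{Im}f_t|$, so the mean of its absolute value is at most $C(1+M_t)$. The harmonic measures at $\tau_1$ and $0$ have density ratio $1+O(1/Y)$. This proves (17).

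**Upper bound.** We show that
$$
M_t\le C(1+|t|). \tag{18}
$$
Put $\delta_t=m_t/2-\log|s_t|\ge0$. By (14),
$$
m_t-Y\le C_0+\ell_t+\delta_t,\qquad \delta_t\le H+\ell_t-2\log|s_t| .
$$
Equations (16) and (17) therefore give
$$
\langle(m_t-Y)^+\rangle\le W_t:=2\langle\ell_t\rangle+C(1+|t|)+CM_t/Y .
$$
Let $\chi=\operatorname{sgn}(\operatorname{Im}\tau)\operatorname{Im}f_t$. On the boundary, $\chi+|\operatorname{Im}q_t|\le m_t-Y$. Hence
$$
M_t\le3W_t+2|\langle\chi\rangle| .
$$
Green's formula gives $\langle\chi\rangle=\pi^{-1}\int_{\mathbb R}\Gamma f_t'\,dx$. On $|x|\le1$ the Poisson formula bounds $|f_t'|$ by $CM_t/Y$. On $|x|\ge1$ integrate by parts and use $|f_t|\le\varepsilon^{1/3}$. We obtain
$$
|\langle\chi\rangle|\le C+CM_t\,(\log Y)/Y .
$$
For small $\varepsilon$ the terms linear in $M_t$ can be absorbed. By (15),
$$
M_t\le C(1+|t|)+C\log(1+M_{t-1}+M_t+M_{t+1}).
$$
The supremum of $M_t/(1+|t|)$ is finite by Lemma 8, so this proves (18).

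**Comparison of two time scales.** Define
$$
\alpha=\Delta\psi_0=\varepsilon(1-\cos q_0)\sin\psi_0,\qquad \beta=\frac{f_T-2f_0+f_{-T}}{\Phi},
$$
where $\Phi=\sum_{|j|<T}(T-|j|)\cos j\omega$. Since $\omega T\le1$, we have $\Phi\ge T^2/2$. Kolmogorov's inequality and (18) give
$$
\langle|\alpha|^{1/2}\rangle\le C,\qquad\langle|\beta|^{1/2}\rangle\le CT^{-1/2}. \tag{19}
$$
The numerator of $\beta$ equals $\sum_{|j|<T}(T-|j|)\Delta\psi_j$. For real $\tau$ and $|j|<T$, Lemma 2 gives
$$
\Delta\psi_j=\varepsilon(1-\cos q_0)\sin(\psi_0+j\omega)+O_{a,T}(\varepsilon^{3/2}).
$$
Hence $|\alpha-\beta|\le\varepsilon^{4/3}$ on $\mathbb R$ for small $\varepsilon$.

On the upper half of the strip, the bounded subharmonic function $|(\alpha-\beta)e^{5i\tau/4}|^{1/2}$ is at most $\varepsilon^{2/3}$ plus $e^{-5Y/8}$ times the Poisson integral of $|\alpha-\beta|^{1/2}$ over $\partial\Sigma_Y$. The lower half is symmetric. For $y=Y-d$, with $d$ fixed, it follows that
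$$
\langle|\alpha-\beta|^{1/2}\rangle_y\le\varepsilon^{1/24}+Ce^{-5d/8}.
$$
On the other hand, (16)–(18) give $\langle\log|\alpha|\rangle_y\ge-H+y-C\ge-d-C'$. Jensen's inequality and (19) now yield
$$
c\,e^{-d/2}\le\langle|\alpha|^{1/2}\rangle_y\le CT^{-1/2}+Ce^{-5d/8}+\varepsilon^{1/24}.
$$
Choose first $d$ large, then $T$ large, and finally $\varepsilon$ small. The inequality is then false. ∎

Set $b_0=1/T$. We have shown that, for **every** $\varepsilon<\varepsilon_0(a)$, either there is a drift, or $(\varepsilon,\omega_*)$ is unsplit and $\omega_*/2\pi$ is irrational.

## V. Stripes under a change of coupling

It remains to show that the second alternative cannot persist on an interval of couplings.

**Lemma 9.** *For fixed $\omega\in(0,2\pi)$, the pair $(\varepsilon,\omega)$ is not unsplit throughout any interval of $\varepsilon$.*

*Proof.* On such an interval the following property holds:

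$(*)$ Every orbit through $P(\theta,z)$, $z>0$, has $q_t$ strictly increasing to $2\pi$ and lies on $W^s(T_\omega)$.

While $(*)$ holds, these orbits form a connected family of critical points of $\mathcal A$. They have a common action, which satisfies $d\mathcal A/d\varepsilon=\sum V\le\mathcal A/\varepsilon$. So the action stays bounded up to any finite right endpoint $\varepsilon_1$.

At $\varepsilon_1$ the limiting orbits are monotone and have finite action. Hence they converge to $T_\omega$ at $q=2\pi$. Convexity and concavity give strict monotonicity as in Lemma 2, so $(*)$ holds at $\varepsilon_1$.

A compact fundamental domain of $(\theta,z)$ enters the local stable manifold within a uniform time, for $\varepsilon\le\varepsilon_1$ near $\varepsilon_1$. The equations of that manifold are analytic in $\varepsilon$, so this remains true slightly beyond $\varepsilon_1$. Strict monotonicity also persists. Thus $(*)$ holds for all larger $\varepsilon$.

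Under $(*)$, the map $(\theta,z)\mapsto(\psi_0,q_0)$ from $\mathbb T\times(0,\infty)$ to $\mathbb T\times(0,2\pi)$ is proper and has degree one. Some orbit therefore has $(\psi_0,q_0)=(\pi,\pi/2)$. For it, $2\pi>u_1=u_0+2\varepsilon$, which is impossible when $\varepsilon\ge\pi$. ∎

*Proof of the theorem.* Suppose that no drift exists for any $\varepsilon$ in an open interval contained in $(0,\varepsilon_0)$. Then each $(\varepsilon,\omega_*(\varepsilon))$ is unsplit, with $\omega_*/2\pi$ irrational. The function $\omega_*$ is lower semicontinuous, because a meeting of $U$ with a local stable manifold persists at a nearby frequency when $\varepsilon$ changes.

The set of unsplit pairs is closed. Indeed, limits of its orbits remain monotone and minimizing, by semicontinuity of the action.

At each unsplit pair, Lemma 3 and (13) give a point $(\theta,z)$ with $d_1\neq0$. The smooth function $z^+(P(\theta,\omega,z))$ of $(\varepsilon,\omega)$ vanishes at all nearby unsplit pairs and has nonzero $\omega$-derivative. So the unsplit set is locally contained in a continuous graph over $\varepsilon$. By compactness of $[a,b]$, on a smaller interval it is covered by finitely many such graphs, which we order as $\varphi_1\le\dots\le\varphi_r$.

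The sets $\{\omega_*\le\varphi_i\}$ are closed, and the last is the whole interval. Take the first one with nonempty interior, and remove the preceding nowhere dense set, if there is one. On some interval we then have $\omega_*=\varphi_i$.

There $\omega_*/2\pi$ is continuous and takes only irrational values, so it is constant. This contradicts Lemma 9. Drifts therefore exist for a dense set of $\varepsilon\in(0,\varepsilon_0)$, and this set is open. ∎

## VI. Conclusions

Arnold diffusion takes place in the stripes of the globally coupled map (1), for four particles and for every larger even number. For an open dense set of small couplings, an open set of ICs travels a distance independent of $K$ along a resonance, within a stripe of width $O(\sqrt K)$. This gives a rigorous basis to the interpretation proposed in [1], for the resonance of two antipodal pairs.

We have not shown that the exceptional set of couplings is empty or has measure zero. An exceptional coupling would require exact coincidence of the two-dimensional separatrices of a circle with irrational rotation number. The constant $b_0$ is not evaluated, and neither the diffusion time nor the measure of the drifting ICs is estimated. Odd particle numbers, the other stripes, and the open billiard of [1] are not treated.
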